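\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage[marginratio=1:1, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rk}{\mathfrak{r}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hor}{\mathrm{hor}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}

\title{The Riemann surface of the Kerr resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

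\begin{abstract}
We determine the Riemann surface of the cutoff resolvent for scalar waves on a Kerr black hole, for every angular momentum $|a|\le m$. In the subextremal case it is the whole logarithmic cover, as Stucker expected. In the extremal case it is the maximal abelian cover of the plane punctured at the integer multiples of the angular velocity of the horizon. This yields a discrete set of quasinormal modes for extremal Kerr, with no restriction on the azimuthal number. We also show that the distance from the origin to the subextremal quasinormal modes on the $n$-th sheet is of exact order $|n|^{-1/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quasinormal modes and branch points}

The complex frequencies at which a perturbed black hole rings are called its quasinormal modes (QNMs). Following Bachelot--Motet-Bachelot \cite{BM} and S\'a Barreto--Zworski \cite{SBZ}, one defines them as the poles of a meromorphically continued resolvent. For Kerr--de Sitter black holes the resolvent continues to the complex plane \cite{Dya,Vas}. An asymptotically flat end creates a branch point at zero frequency, which is the source of Price's law \cite{Lea,Hin}. A rotating degenerate horizon creates further branch points. One must therefore ask on which Riemann surface the resolvent and its poles live. We answer this question for the whole Kerr family.

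Let $g$ be the Kerr metric with mass $m>0$ and specific angular momentum $a\in[-m,m]$, and put
\[
\mu=r^2-2mr+a^2,\qquad \rk^2=r^2+a^2\cos^2\theta,\qquad r_+=m+\sqrt{m^2-a^2}.
\]
In Boyer--Lindquist coordinates we have $\rk^2\Box_g(e^{-i\sigma t}u)=e^{-i\sigma t}L(\sigma)u$ for functions $u$ on $X_+=(r_+,\infty)\times\Sph^2$, where
\begin{equation}\label{L}
\begin{split}
L(\sigma)&=-\partial_r\mu\partial_r-\mu^{-1}\bigl((r^2+a^2)\sigma-aD_\varphi\bigr)^2+A(\sigma),\\
A(\sigma)&=\Delta_{\Sph^2}+a^2\sigma^2\sin^2\theta-2a\sigma D_\varphi .
\end{split}
\end{equation}
Here $D=-i\partial$ and $\Delta_{\Sph^2}\ge0$. We write $H_k=\ker(D_\varphi-k)\subset L^2(\Sph^2)$.

For $|a|<m$, Stucker \cite[Theorem 1.1]{Stu} continued the cutoff resolvent to $-\pi<\arg\sigma<2\pi$, and stated the expectation that it continues to every sheet of the logarithmic cover \cite[Remark 1.2]{Stu}. Gajic and Warnick \cite{GW24} constructed the QNMs in a smaller sector by Gevrey methods. For degenerate horizons, the continuation results known to us concern static spacetimes: extremal Reissner--Nordstr\"om \cite{GW21} and the Majumdar--Papapetrou family, where Tang and Tao \cite{TT} reach $-\frac\pi2<\arg\sigma<\frac{3\pi}2$.

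Extremal Kerr has been studied one separated mode at a time. Teixeira da Costa \cite{TdC} proved mode stability. It is known in the physics literature that the Green function of a mode with azimuthal number $k$ branches at $0$ and at the superradiant bound $ak/2m^2$ \cite{CGZ,CL}. Chen, Zhang, Cao and Jing \cite{CZCJ} accordingly label sheets by two integers, and compute gravitational QNMs on several of them. Results of this kind do not show that the sum over all modes converges, or that the QNMs of all modes together form a discrete set.

\subsection{Meromorphic continuation to all sheets}

Define the set of \emph{thresholds} by
\[
\T=\{0\}\quad\text{if } |a|<m,\qquad \T=\tfrac1{2m}\Z\quad\text{if } |a|=m,
\]
and let $\Lambda\to\C\setminus\T$ be the maximal abelian cover. A point of $\Lambda$ is a number $\sigma\notin\T$ together with a real value of $\arg(\sigma-\tau)$ for each $\tau\in\T$, all but finitely many of which lie in $(-\frac\pi2,\frac{3\pi}2)$. The surface $\Lambda$ is connected, and its deck transformations add multiples of $2\pi$ to finitely many of these arguments. For $|a|<m$ it is the logarithmic cover. The \emph{physical half-plane} is the subset on which all the arguments lie in $(0,\pi)$.

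For $|a|<m$, let $P(\sigma)=e^{i\sigma t_*}\Box_ge^{-i\sigma t_*}$ be the spectral family of \cite{Stu}. It acts on the Sobolev spaces $\bar H^s(X)$ of extendable distributions on a slice $X=(r_0,\infty)\times\Sph^2$ that crosses the horizon. We recall its definition, and that of the large radius $R_0$, in Section \ref{s:sub}. Put $\alpha=2(m+m^2/\sqrt{m^2-a^2})$ and
\[
\Omega_s=\{\sigma\in\Lambda:\ \alpha\Im\sigma>\tfrac12-s\}.
\]
For $s>\frac12$ these sets are connected, and they exhaust $\Lambda$. For $|a|=m$, let $P(\sigma)=\rk^{-2}L(\sigma)$ on $X_+$. When $\Im\sigma$ is large, $P(\sigma)^{-1}f$ denotes the unique square integrable solution of $P(\sigma)u=f$; see Lemma \ref{physical}.

\begin{thm}\label{main}
For every $|a|\le m$, the cutoff resolvent $R_\chi(\sigma)=\chi P(\sigma)^{-1}\chi$ continues meromorphically, with poles of finite rank, from the region $\Im\sigma\gg0$ of the physical half-plane to all of $\Lambda$. More precisely:
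\begin{enumerate}
\item[(i)] If $|a|<m$, $\chi\in C_c^\infty(\bar X)$ and $s>\frac12$, then $R_\chi(\sigma):\bar H^{s-1}(X)\to\bar H^s(X)$ is meromorphic on $\Omega_s$.
\item[(ii)] If $|a|=m$, $\chi\in C_c^\infty(X_+)$ and $s\in\R$, then $R_\chi(\sigma):H^{s-1}\to H^s$ is meromorphic on $\Lambda$.
\end{enumerate}
Call $\chi$ admissible if $\chi=1$ on $\{r\le R\}$ for some $R>R_0$ in case \textup{(i)}, or on some shell $\{r_1<r<r_2\}$ in case \textup{(ii)}. For admissible $\chi$ the poles are exactly the quasinormal modes of Definition \ref{defqnm}. In particular, these form a discrete subset of $\Lambda$.
\end{thm}

No smaller surface will do.

\begin{thm}\label{optimal}
Let $|a|\le m$ and let $\chi$ be admissible. If a deck transformation $\gamma$ of $\Lambda$ satisfies $R_\chi\circ\gamma=R_\chi$, then $\gamma$ is the identity. Thus every threshold is a branch point of infinite order, and $\Lambda$ is the Riemann surface of the cutoff resolvent.
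\end{thm}

\begin{rmk}
In (ii) the cutoff vanishes near the horizon, as in \cite{TT}. A statement valid on all of $\Lambda$ requires this; see Remark \ref{nohorizon}. We prove no estimates up to the extremal horizon on the sheets next to the physical half-plane, and none as $|\sigma|\to\infty$.
\end{rmk}

Part (i) builds on the Fredholm theory of \cite{Stu}. There, complex scaling \cite{AC,SZ} is carried out inside $\C^3$, which limits the scaling angle to $(-\pi,\pi)$. We scale only the radial variable, along a slow spiral, and compare different angles by separating variables.

Part (ii) is the main work, and uses nothing from \cite{Stu}. As in Dyatlov's treatment of Kerr--de Sitter \cite{Dya}, we assemble the resolvent from radial Green operators. These must be estimated at bounded frequency, uniformly in the angular numbers $\ell\ge|k|$. If $|k|/\ell$ is small, the radial operator is coercive on a contour that may wind any fixed number of times at each end. If $|k|$ is comparable to $\ell$, the ergoregion produces a turning point and an oscillatory zone that reaches the horizon. Here we rotate $r-m$ by an angle of size $1/\ell$, which gives the imaginary part of the potential a sign. Scaling angles that vanish in the semiclassical limit are familiar from \cite{Mar}. Ours is so small that the rotation changes the Cauchy data of a solution by a bounded matrix, and it can therefore be applied to sources that are not analytic.

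\subsection{Quasinormal modes near the thresholds}

By \cite[Theorem 1.6]{Stu}, subextremal QNMs do not accumulate at $0$ within closed subsectors of $-\pi<\arg\sigma<2\pi$. Accumulation further along the cover was left open \cite[Remark 1.7]{Stu}. We show that it occurs on the cover as a whole but in no sector of finite angle, and we find its rate.

\begin{thm}\label{low}
Let $|a|<m$. There is $c>0$ such that no quasinormal mode satisfies
\[
|\sigma|^2\,(1+|\arg\sigma|)\le c .
\]
This is sharp: there is $C$ such that for each $n\in\Z$ with $|n|$ large, some quasinormal mode satisfies $\arg\sigma-2\pi n\in(-\frac\pi2,\frac{3\pi}2)$ and $|\sigma|\le C|n|^{-1/2}$.
\end{thm}

At superradiant thresholds of extremal Kerr, accumulation occurs already at a finite angle.

\begin{thm}\label{super}
Let $a=m$ and $k\ge2$. Let $\lambda$ be the smallest eigenvalue of $A(\frac k{2m})$ on $H_k$. Then $\delta=(k^2-\lambda-\frac14)^{1/2}$ is positive, and there are $c\in\R$ and quasinormal modes $\sigma_n$, $n\to+\infty$, with $\arg\sigma_n\to0$ and
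\[
\log\Bigl(\sigma_n-\frac k{2m}\Bigr)=c-\frac{\pi n}\delta+i\vartheta+o(1),\qquad
\vartheta=\pi+\frac1{2\delta}\log\frac{\cosh\pi(k+\delta)}{\cosh\pi(k-\delta)}\in\Bigl(\frac{3\pi}2,2\pi\Bigr).
\]
\end{thm}

\begin{rmk}
Geometric sequences of this type were found by Detweiler \cite{Det} through formal matching; see also \cite{CL,CZCJ}. Theorem \ref{super} is a rigorous version of that computation. Since $\vartheta>\frac{3\pi}2$, the sequence lies beyond the customary vertical branch cut.
\end{rmk}

Theorems \ref{optimal} and \ref{low} rest on the monodromy of the radial equation around $r=\infty$. For a fixed mode this is a familiar tool \cite{CLMR}, and its exponent is the renormalized angular momentum of \cite{MST}. For Theorem \ref{low} we control it uniformly in $k$ and $\ell$.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{s:pre} collects facts about the angular and radial equations.
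\item Section \ref{s:sub} treats large scaling angles and proves Theorem \ref{main}(i).
\item Section \ref{s:ext} proves Theorem \ref{main}(ii). Its core is Proposition \ref{key}.
\item Section \ref{s:mon} studies the monodromy and proves Theorem \ref{optimal}.
\item Section \ref{s:thr} proves Theorems \ref{low} and \ref{super}.
\end{itemize}

\section{Preliminaries}\label{s:pre}

\subsection{The angular operator}

Although $A(\sigma)$ is not self-adjoint, the growing gaps in the spectrum of $\Delta_{\Sph^2}$ allow us to separate variables. This is standard perturbation theory; compare \cite[\S V.4]{Kat} and \cite{FS}.

\begin{lemma}\label{angular}
Let $\sigma$ range over a disc centered at $0$, and let $\ell_0$ be any sufficiently large integer. There are finite rank projections $\Pi_k(\sigma)$, $|k|<\ell_0$, and rank one projections $\Pi_{k\ell}(\sigma)$, $\ell\ge\max(\ell_0,|k|)$, with smooth kernels and ranges in $H_k$. They are holomorphic in $\sigma$, commute with $A(\sigma)$ and $D_\varphi$, and sum strongly to the identity. The eigenvalue of $A(\sigma)$ on $\ran\Pi_{k\ell}$ is
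\begin{equation}\label{eig}
\lambda_{k\ell}(\sigma)=\ell(\ell+1)-2ak\sigma+O(|\sigma|^2),
\end{equation}
uniformly in $k,\ell$. For $j=0,1$,
\begin{equation}\label{riesz}
\sum_{k,\ell}\|\Pi_{k\ell}f\|^2\le C\|f\|^2,\qquad
\Bigl\|\sum_{k,\ell}\Pi_{k\ell}f_{k\ell}\Bigr\|^2_{H^j(\Sph^2)}\le C\sum_{k,\ell}(1+\ell)^{2j}\|f_{k\ell}\|^2 .
\end{equation}
If the disc is small, one may take $\ell_0=0$.
\end{lemma}

\begin{proof}
On $H_k$, the operator $A(\sigma)$ differs by a constant from $B=\Delta_{\Sph^2}+a^2\sigma^2\sin^2\theta$, and $\|B-\Delta_{\Sph^2}\|\le a^2|\sigma|^2$. Let $\Pi_{k\ell}$ and $\Pi_k$ be the Riesz projections of $B|_{H_k}$ for the circles $|\lambda-\ell(\ell+1)|=\max(\ell,1)$ and $|\lambda|=\ell_0^2$. These circles have distance $\max(\ell,1)$ and $\ell_0$ from the spectrum of $\Delta_{\Sph^2}$. The resolvent identity gives the rank statements, \eqref{eig}, and
\[
\|\Pi_{k\ell}(\sigma)-\Pi_{k\ell}(0)\|\le C/(1+\ell).
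\]
The right side is square summable in $\ell$, and the $H_k$ are orthogonal. This proves the first inequality in \eqref{riesz}, and the second for $j=0$. Applying $B$ gives the second for $j=2$, and interpolation gives $j=1$.

On the circle $|\lambda|=N^2$, the distance to the spectrum of $\Delta_{\Sph^2}$ is at least $c(N+|\lambda-N^2|)$. The Riesz projections of $B$ and $\Delta_{\Sph^2}$ for this circle thus differ by $O(1/N)$, which proves completeness.
\end{proof}

We call these projections \emph{blocks}. If $\Pi$ is a block and $F$ is entire, then $F(A(\sigma))\Pi(\sigma)$ is defined by a Cauchy integral and is holomorphic in $\sigma$.

\subsection{Outgoing and ingoing solutions}

On an eigenfunction of $A(\sigma)$ in $H_k$ with eigenvalue $\lambda$, the equation $L(\sigma)u=0$ becomes
\begin{equation}\label{rad}
-(\mu u')'-\frac{K^2}{\mu}u+\lambda u=0,\qquad K=(r^2+a^2)\sigma-ak .
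\end{equation}
We use the following classical result \cite[Chapter 7, \S2]{Olv}. The dependence on parameters is holomorphic because the solution is a locally uniformly convergent Volterra series.

\begin{lemma}\label{ode}
Let $q$ be bounded and holomorphic for $|y|>R$, let $\eta\in\C$, and let $\kappa\ne0$ be given with a value of $\arg\kappa$. The equation
\[
w''+\bigl(\kappa^2+2\kappa\eta y^{-1}+q(y)y^{-2}\bigr)w=0
\]
has a unique solution on the logarithmic cover of $\{|y|>R\}$ with $w=e^{i\kappa y}y^{i\eta}(1+O(1/y))$ in closed subsectors of $-\pi<\arg\kappa+\arg y<2\pi$. It is holomorphic in $\log\kappa$, $\eta$ and $q$. In closed subsectors of
\begin{equation}\label{sector}
0<\arg\kappa+\arg y<\pi
\end{equation}
it decays exponentially with all derivatives, and every solution not proportional to it grows exponentially.
\end{lemma}

In the variable $y=r-m$, the function $w=\mu^{1/2}u$ solves such an equation with $\kappa=\sigma$ and $\eta=2m\sigma$. This defines the \emph{outgoing solution} $u_\infty(r;\sigma,\lambda)$ of \eqref{rad}, holomorphic in $(\sigma,\lambda)\in\Lambda\times\C$.

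If $|a|=m$, then in the variable $y=1/(r-m)$ equation \eqref{rad} reads
\[
\partial_y^2u+\bigl((\kappa+2m\sigma y^{-1}+\sigma y^{-2})^2-\lambda y^{-2}\bigr)u=0,\qquad \kappa=2m^2\Bigl(\sigma-\frac{ak}{2m^2}\Bigr).
\]
Since $ak/2m^2\in\T$, the argument of $\kappa$ is defined on $\Lambda$. Lemma \ref{ode}, again with $\eta=2m\sigma$, gives a solution $u_\hor(r;\sigma,\lambda)$, holomorphic on $\Lambda\times\C$. We call its multiples \emph{ingoing}.

For any $a$, the substitution $u=\exp(-i\int K\mu^{-1}dr)\,w$ turns \eqref{rad} into
\begin{equation}\label{ing}
(\mu w')'-2iKw'-(iK'+\lambda)w=0 .
\end{equation}
If $|a|<m$, then $r_+$ is a regular singular point with exponents $0$ and $2iK(r_+)/\mu'(r_+)$. We then call $u$ \emph{ingoing} if $w$ is smooth, equivalently analytic, at $r_+$.

\begin{defn}\label{defqnm}
A point $\sigma\in\Lambda$ is a \emph{quasinormal mode} if $u_\infty(\cdot\,;\sigma,\lambda)$ is ingoing for some $k\in\Z$ and some eigenvalue $\lambda$ of $A(\sigma)$ on $H_k$.
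\end{defn}

On the range of a block $\Pi$ we obtain the system \eqref{rad} with the matrix $A=A(\sigma)$ in place of $\lambda$. Its solutions that are square integrable along a ray in \eqref{sector} are exactly
\begin{equation}\label{system}
u_\infty(r;\sigma,A)S,\qquad S\in\ran\Pi .
\end{equation}
Indeed, these solutions decay exponentially by the Cauchy formula. Putting $A$ in triangular form and using Lemma \ref{ode} shows that the square integrable solutions have dimension at most $\dim\ran\Pi$. The same holds for $u_\hor$.

The \emph{monodromy} $\M$ continues a solution of \eqref{rad} once counterclockwise around a large circle in the $r$-plane. Conservation of the Wronskian gives $\det\M=1$. If a deck transformation $\gamma$ adds $2\pi n$ to $\arg\sigma$, and for $|a|=m$ adds $2\pi n'$ to $\arg\kappa$, then comparing the sectors \eqref{sector} gives
\begin{equation}\label{deck}
u_\infty(\gamma\sigma)\in\C\,\M^nu_\infty(\sigma),\qquad u_\hor(\gamma\sigma)\in\C\,\M^{-n'}u_\hor(\sigma).
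\end{equation}

\subsection{An energy identity on complex contours}

Put $r=m+e^z+\frac14(m^2-a^2)e^{-z}$, so that $dr/dz=\mu^{1/2}$, and let $v=\mu^{1/4}u$. Equation \eqref{rad} with right side $f$ becomes
\begin{equation}\label{liou}
-\partial_z^2v+Vv=\mu^{1/4}f,\qquad V=\lambda+\frac14-\frac{K^2+\frac14(m^2-a^2)}\mu .
\end{equation}
We write $v_\infty$, $v_\hor$ for the transforms of $u_\infty$, $u_\hor$. A \emph{contour} is a smooth curve $z=x+ib(x)$ with $|b'|\le1$, and we set $\dot z=1+ib'$. If $v$ solves the homogeneous equation, then $w(x)=v(x+ib(x))$ satisfies
\begin{equation}\label{energy}
(\dot z^{-1}w'\bar w)'=\dot z^{-1}|w'|^2+\dot zV|w|^2 .
\end{equation}
We call the contour \emph{elliptic} on an interval if $|V-p|\le p/4$ there for some positive function $p$. The right side of \eqref{energy} then has real part at least $\frac12(|w'|^2+p|w|^2)$, and modulus at most $2(|w'|^2+p|w|^2)$.

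\begin{lemma}\label{cacc}
Suppose the contour is elliptic on $[x_0,x_1)$, where $x_0+1<x_1\le\infty$. Suppose $w\not\equiv0$ and $\Re(\dot z^{-1}w'\bar w)$ has a nonpositive limit at $x_1$. Then $\Re(\dot z^{-1}w'\bar w)<0$ on $[x_0,x_1)$, and
\[
\int_{x_0+1}^{x_1}\bigl(|w'|^2+p|w|^2\bigr)\,dx\le16\int_{x_0}^{x_0+1}|w|^2\,dx .
\]
\end{lemma}

\begin{proof}
The function $\Re(\dot z^{-1}w'\bar w)$ is strictly increasing, which gives the first claim. Multiplying \eqref{energy} by $\zeta^2$, where $\zeta=\min(x-x_0,1)$, and integrating gives
\[
\frac12\int_{x_0}^{x_1}\zeta^2\bigl(|w'|^2+p|w|^2\bigr)\le2\int_{x_0}^{x_0+1}\zeta|w'||w|\le\int_{x_0}^{x_0+1}\Bigl(\frac14\zeta^2|w'|^2+4|w|^2\Bigr).\qedhere
\]
\end{proof}

\section{Large scaling angles for the subextremal spectral family}\label{s:sub}

\subsection{The complex scaled operator and its Fredholm property}

Let $|a|<m$. We recall the setting of \cite[Section 3]{Stu}. The slice is $X=(r_0,\infty)\times\Sph^2$ with $m<r_0<r_+$, and the coordinates are
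\[
t_*=t+\int\Bigl(\frac{r^2+a^2}\mu+h\Bigr)dr,\qquad \varphi_*=\varphi+\Phi(r),\qquad \Phi'=\frac a\mu .
\]
Here $h$ is a suitable smooth function, equal to $-(r^2+a^2)/\mu$ beyond a large radius $R_0$. We write $\varphi$ for $\varphi_*$. The operator $\rk^2P(\sigma)$ commutes with $D_\varphi$ and $A(\sigma)$. On $H_k$, for $r>r_+$, it equals $e^{i\Theta}L(\sigma)e^{-i\Theta}$ with $\Theta'=K/\mu+\sigma h$. For $r>R_0$ its coefficients are rational in $r$, and we may take $\Theta=-k\Phi$, which is bounded and holomorphic in $|r|>R_0$.

Fix $B>\pi$, $R_1>2R_0$ and a small $\varepsilon>0$. Choose $\psi\in C^\infty(\R;[0,1])$ that vanishes on $(-\infty,\log R_1]$, equals $1$ near $+\infty$, and satisfies $0\le\psi'\le\varepsilon/B$. For $|\beta|\le B$, let $r_\beta=re^{i\beta\psi(\log r)}$, regarded as a point of the logarithmic cover. Define $P_\beta(\sigma)$ on $X$ by replacing $r$ and $\partial_r$ in $P(\sigma)$ with $r_\beta$ and $(r_\beta')^{-1}\partial_r$. Put
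\[
\Lambda_\beta=\{\sigma\in\Lambda:0<\arg\sigma+\beta<\pi\},\qquad \X^s=\{u\in\bar H^s(X):P(0)u\in\bar H^{s-1}(X)\}.
\]
We quote the following facts, in which $s>\frac12$.
\begin{itemize}
\item[(S1)] For $|\beta|<\pi$ and $\sigma\in\Lambda_\beta\cap\Omega_s$, the operator $P_\beta(\sigma):\X^s\to\bar H^{s-1}(X)$ is Fredholm \cite[Proposition 3.4]{Stu}.
\item[(S2)] For $\sigma\in\Lambda_0$, the operator $P_0(\sigma)=P(\sigma)$ is invertible on these spaces \cite[Proposition 3.14]{Stu}.
\item[(S3)] For $u\in\X^1$, one has $\|u\|_{\bar H^1}\le C(\|P(\sigma)u\|_{L^2}+\|u\|_{L^2})$, uniformly for small $\sigma\in\C$ \cite[Lemma 5.1]{Stu}.
\end{itemize}

\begin{prop}\label{fred}
For $|\beta|\le B$, $s>\frac12$ and $\sigma\in\Lambda_\beta\cap\Omega_s$, the operator $P_\beta(\sigma):\X^s\to\bar H^{s-1}(X)$ is Fredholm of index zero. Its kernel consists of smooth functions.
\end{prop}

\begin{proof}
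In $r>R_0$, the principal symbol in Euclidean coordinates is $e^{-2i\beta\psi}|\xi|^2(1+O(\varepsilon+R_0^{-1}))$. It is thus uniformly elliptic there. Elements of $\X^s$ lie in $H^{s+1}$ on $r>R_0+1$, so $P_\beta(\sigma)$ is bounded and norm continuous in $(\beta,\sigma)$.

The symbol at spatial infinity is $e^{-2i\beta}|\xi|^2-\sigma^2$, which does not vanish. The scattering calculus \cite{Mel} therefore provides a parametrix $Q_2:H^{s-1}\to H^{s+1}$ in $r>R_0+1$ with compact errors. Next, choose $\beta'\in(-\pi,\pi)$ such that $\Lambda_{\beta'}$ contains a point over the same complex number as $\sigma$. By (S1), $P_{\beta'}(\sigma)$ has an inverse $Q_1$ modulo compact operators, and $P_{\beta'}(\sigma)=P_\beta(\sigma)$ in $r<R_1$.

Let $\zeta_1+\zeta_2=1$ be a radial partition of unity subordinate to $\{r<R_1\}$ and $\{r>R_0+1\}$. Let $\tilde\zeta_j$ be radial cutoffs supported in the same sets, with $\tilde\zeta_j\zeta_j=\zeta_j$. The commutators of $P_\beta(\sigma)$ with these four functions have order one and compact support in the elliptic region. They are thus compact from $\X^s$ to $\bar H^{s-1}$. Hence $\tilde\zeta_1Q_1\zeta_1+\tilde\zeta_2Q_2\zeta_2$ is a two-sided inverse of $P_\beta(\sigma)$ modulo compact operators. The set of allowed pairs $(\beta,\sigma)$ is connected, so the index vanishes by (S2).

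As $s$ increases, the kernel can only shrink, while by density the dimension of the cokernel can only grow. Since the index is zero, the kernel does not change, and so it consists of smooth functions.
\end{proof}

\subsection{Independence of the scaling angle}

\begin{lemma}\label{compare}
Let $|\beta_1|,|\beta_2|\le B$ and $\sigma\in\Lambda_{\beta_1}\cap\Lambda_{\beta_2}\cap\Omega_s$. Then $P_{\beta_1}(\sigma)$ is invertible if and only if $\sigma$ is not a quasinormal mode. In that case $P_{\beta_1}(\sigma)^{-1}f=P_{\beta_2}(\sigma)^{-1}f$ in $r<R_1$, for all $f\in\bar H^{s-1}(X)$ supported in $r<R_1$.
\end{lemma}

\begin{proof}
Let $u\in\X^s$ solve $P_{\beta_1}(\sigma)u=f$, and let $\Pi$ be a block with range in $H_k$. For $r>R_0$ beyond $\supp f$, the function $\Pi u$ is square integrable and solves a system of ordinary differential equations. By \eqref{system},
\begin{equation}\label{tail}
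\Pi u=e^{-ik\Phi(r_{\beta_1})}u_\infty(r_{\beta_1};\sigma,A)S
\end{equation}
there, for some $S\in\ran\Pi$. Replace $r_{\beta_1}$ by $r_{\beta_2}$ in this formula. The result still decays exponentially. We obtain $\tilde u\in\X^s$ with $\tilde u=\Pi u$ in $r<R_1$ and $P_{\beta_2}(\sigma)\tilde u=\rk^{-2}\Pi\rk^2f$.

Suppose $f=0$ and $u\ne0$, and choose $\Pi$ with $\Pi u\ne0$. Applying a polynomial in $A$ and taking a component, we obtain a nonzero smooth separated solution of the form \eqref{tail}. Up to a smooth nonvanishing factor, its radial part solves \eqref{ing}. It is thus analytic at $r_+$, and cannot vanish identically for $r>r_+$. So $\sigma$ is a quasinormal mode. Conversely, a quasinormal mode gives an element of the kernel through \eqref{tail}. Since the index is zero, the first claim follows.

For the second claim, apply the construction to $u_j=P_{\beta_j}(\sigma)^{-1}f$, $j=1,2$, passing to the angle $\beta_2$ in both cases. Injectivity gives $\tilde u_1=\tilde u_2$. So $\Pi u_1=\Pi u_2$ in $r<R_1$ for every block $\Pi$.
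\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Choose $R_1$ with $\supp\chi\subset\{r<R_1\}$. The sets $\Lambda_\beta\cap\Omega_s$ are connected, and two of them meet whenever the angles differ by less than $\pi$. Start from (S2) and change $\beta$ in steps of at most $\pi/2$. At each step, Lemma \ref{compare} gives a point at which $P_\beta(\sigma)$ is invertible. The analytic Fredholm theorem then shows that $P_\beta(\sigma)^{-1}$ is meromorphic on $\Lambda_\beta\cap\Omega_s$, with poles of finite rank at the quasinormal modes. By the same lemma, the families $\chi P_\beta(\sigma)^{-1}\chi$ agree on overlaps. They continue $R_\chi$ to $\Omega_s\cap\{-B<\arg\sigma<B+\pi\}$, and $B$ is arbitrary.

Let $\chi$ be admissible, and let $\sigma_0\in\Lambda_\beta\cap\Omega_s$ be a quasinormal mode. Take $u_0=\Pi u_0\ne0$ in the kernel of $P_\beta(\sigma_0)$, with $S$ as in \eqref{tail}. Let $\zeta(r)$ equal $1$ near $\{r\le R_0\}$ and $0$ near $\{r\ge R\}$, and set
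\[
u(\sigma)=\zeta u_0+(1-\zeta)e^{-ik\Phi(r_\beta)}u_\infty(r_\beta;\sigma,A(\sigma))\Pi(\sigma)S .
\]
Then $f(\sigma)=P_\beta(\sigma)u(\sigma)$ is holomorphic, is supported in $r\le R$, and vanishes at $\sigma_0$. But $R_\chi(\sigma)f(\sigma)=\chi u(\sigma)$ tends to $\chi u_0\ne0$. So $R_\chi$ has a pole at $\sigma_0$.
\end{proof}

\section{The resolvent of the extremal Kerr black hole}\label{s:ext}

By scaling and the reflection $\varphi\mapsto-\varphi$, we may assume in this section that $a=m=1$. Then $r=1+e^z$, and the potential in \eqref{liou} is
\begin{equation}\label{Vext}
V=\lambda+\tfrac14-W^2,\qquad W=\kappa e^{-z}+2\sigma+\sigma e^z,\qquad\kappa=2\sigma-k .
\end{equation}
Theorem \ref{main}(ii) will follow from the next estimate.

\begin{prop}\label{key}
Let $\mathcal K\subset\Lambda$ be compact, $I\subset\R$ a compact interval, and $C_0>0$. There are $\ell_1$ and $C$ such that the following holds for $\sigma\in\mathcal K$, $\ell\ge\ell_1$, $|k|\le\ell$ and $|\lambda-\ell^2|\le C_0\ell$. Suppose $-v''+Vv=f$ on $\R$, with $f\in L^2$ supported in $I$. Suppose $v$ is a multiple of $v_\hor$ to the left of $I$, and of $v_\infty$ to the right. Then
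\[
\|v'\|_{L^2(I)}+\ell\|v\|_{L^2(I)}\le C\|f\|_{L^2}.
\]
In particular, $v_\hor$ and $v_\infty$ are linearly independent.
\end{prop}

\subsection{The resolvent in the physical half-plane}

The Wronskian $\W_k(\sigma,\lambda)=\mu(u_\hor'u_\infty-u_\hor u_\infty')$ is holomorphic on $\Lambda\times\C$. Where it is nonzero, let $G_k(\sigma,\lambda)$ be the operator whose kernel with respect to $dr'$ is
\[
\W_k(\sigma,\lambda)^{-1}\,u_\hor(\min(r,r');\sigma,\lambda)\,u_\infty(\max(r,r');\sigma,\lambda).
\]
For a compactly supported right side in \eqref{rad}, it gives the unique solution that is ingoing near the horizon and outgoing near infinity. The same holds with $A(\sigma)$ in place of $\lambda$ on the range of a block, provided $\W_k(\sigma,A(\sigma))$ is invertible there. Let $\mathcal H=L^2(X_+,(r^2+1)^2\mu^{-1}dr\,d\omega)$, where $d\omega$ is the area element of $\Sph^2$.

\begin{lemma}\label{physical}
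Let $\sigma$ lie in the physical half-plane, with $\Im\sigma\ge1$. Then $\sigma$ is not a quasinormal mode. For each compactly supported $f\in L^2(X_+)$ there is exactly one $u\in\mathcal H$ with $L(\sigma)u=f$. It satisfies $\Pi u=G_k(\sigma,A(\sigma))\Pi f$ for every block $\Pi$ with range in $H_k$.
\end{lemma}

\begin{proof}
Put
\[
\tilde\sigma=\sigma-\frac k{r^2+1},\qquad n=\frac{k\,\rk^2}{(r^2+1)\sin\theta},\qquad c=\frac{(r^2+1)^2}\mu-\sin^2\theta .
\]
Then $|n|\ge|k|/(2\sin\theta)$ and $\mu^{1/2}|\partial_r\tilde\sigma|\le|n|$, and $c$ is comparable to the weight of $\mathcal H$. On $H_k$,
\[
L(\sigma)=-\partial_r\mu\partial_r-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+n^2-2n\tilde\sigma\sin\theta-c\tilde\sigma^2 .
\]
Let $\mathcal E(u)=\int(\mu|\partial_ru|^2+|\partial_\theta u|^2+n^2|u|^2+c|\tilde\sigma u|^2)\,dr\,d\omega$. For test functions with values in $H_k$, we have in $L^2(dr\,d\omega)$
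\[
-\Im\langle L(\sigma)u,\tilde\sigma u\rangle=(\Im\sigma)\,\mathcal E(u)-\Im\int\mu(\partial_r\tilde\sigma)(\partial_ru)\bar u\,dr\,d\omega\ \ge\ \tfrac12\mathcal E(u).
\]
For fixed $k$ and $\sigma$, the form $\langle L(\sigma)u_1,\tilde\sigma u_2\rangle$ is bounded on the completion of these test functions with respect to $\mathcal E$. The Lax--Milgram lemma solves the $H_k$ component of the equation, with $\|c^{1/2}u_k\|\le\|c^{1/2}\tilde\sigma u_k\|\le2\|c^{-1/2}f_k\|$. Summing over $k$ gives a solution in $\mathcal H$.

A quasinormal mode would give a separated solution that decays exponentially at both ends. It would lie in the completion, contradicting coercivity. So $\W_k(\sigma,A(\sigma))$ is invertible on each block. The formula for $\Pi u$ now follows from \eqref{system} at both ends, and it implies uniqueness.
\end{proof}

\subsection{Uniform estimates at large angular momentum}

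The first case below is an elliptic estimate. An estimate of this kind for Schwarzschild, in a small sector, is proved in \cite{Stu26}. The second case is caused by the ergoregion.

\begin{proof}[Proof of Proposition \ref{key}]
On $\mathcal K$, the quantities $|\sigma|$, $\arg\sigma$ and $\arg\kappa$ are bounded uniformly in $k$. Moreover $\arg\kappa\in(-\frac\pi2,\frac{3\pi}2)$ for all but finitely many $k$. We distinguish two cases, using a constant $\varepsilon>0$ that is fixed in the first.

\emph{Case 1: $|k|\le\varepsilon\ell$.} For some $T$ depending only on $\mathcal K$ and $I$, there is a contour with
\[
b=0\ \text{ on } I,\qquad b=\tfrac\pi2-\arg\sigma\ \text{ for } x\ge T,\qquad b=\arg\kappa-\tfrac\pi2\ \text{ for } x\le-T .
\]
Continue $v$ analytically on each side of $I$, and let $w$ be its restriction to the contour. By Lemma \ref{ode}, $w$ and $w'$ decay faster than any exponential in $|x|$.

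Put $W_0=|\sigma|e^x$ for $x\ge T$, $W_0=|\kappa|e^{-x}$ for $x\le-T$, and $W_0=0$ otherwise. Then $|W-iW_0|\le C(1+\varepsilon\ell)$ on the contour. With $p=\ell^2+W_0^2$, this gives $|V-p|\le C(\varepsilon+\ell^{-1})p$. Fix $\varepsilon$ so that the whole contour is elliptic for large $\ell$. Integration by parts gives
\[
\frac12\int\bigl(|w'|^2+\ell^2|w|^2\bigr)dx\le\Re\int_If\bar w\,dx,
\]
which implies the estimate.

\emph{Case 2: $\varepsilon\ell\le|k|\le\ell$.} Let $\varsigma=-\operatorname{sgn}k$. For large $\ell$, we have $\arg\kappa=O(1/\ell)$ if $\varsigma=1$, and $\arg\kappa=\pi+O(1/\ell)$ if $\varsigma=-1$. Let $x_0>\max I$ and $M$ be large constants, and let $\ell\ge2M$. Choose a contour with
\[
b=b_0:=-\varsigma M/\ell\ \text{ for } x\le x_0+1,\qquad b=\tfrac\pi2-\arg\sigma\ \text{ for } x\ge T,
\]
where $T$ depends only on $x_0$ and $\mathcal K$. On $[x_0,\infty)$ we have $|W-iW_0|\le e^{-x_0}\ell+C(x_0)$, with $W_0$ as before. Fix $x_0$ so that the contour is elliptic there for large $\ell$. For $x\le x_0+1$ we have $W=-ke^{-z}+O(e^{-x})$, and hence
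\[
V=\ell^2-k^2e^{-2x}e^{2i\varsigma M/\ell}+O(\ell e^{-2x}),
\]
with a constant independent of $M$. Since $k^2\sin(2M/\ell)\ge\varepsilon^2M\ell$, we can fix $M$ so large that
\begin{equation}\label{sign}
-\varsigma\Im V\ge\ell e^{-2x}\quad\text{and}\quad|V|\le C\ell^2e^{-2x}\qquad\text{for } x\le x_0+1,
\end{equation}
and also $0<\arg\kappa-b_0<\pi$. The last condition makes $v_\hor$ decay along the left end of the contour.

We now move the inhomogeneous equation to the contour. The vector $U=(v,v'/\ell)^{\mathsf T}$ solves
\[
U'=\ell\mathcal AU-\ell^{-1}\begin{pmatrix}0\\f\end{pmatrix},\qquad\mathcal A(z)=\begin{pmatrix}0&1\\ \ell^{-2}V(z)&0\end{pmatrix}.
\]
Let $F(z)$ be an entire fundamental matrix of the homogeneous system, and put $\Psi(x)=F(x+ib_0)F(x)^{-1}$. The matrix $\mathcal A$ is uniformly bounded near $I$, and $\ell|b_0|=M$. By Gr\"onwall's inequality, $\Psi$ and $\Psi^{-1}$ are uniformly bounded on $I$. Write $\Psi U=(w,w_1)^{\mathsf T}$. Then
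\begin{equation}\label{shifted}
w'=\ell w_1+\ell^{-1}f_1,\qquad \ell w_1'=V(x+ib_0)w+f_2,\qquad |f_1|+|f_2|\le C|f| .
\end{equation}
Outside $I$, the function $w$ is the analytic continuation of $v$ to $x+ib_0$. For $x\ge x_0+1$ we redefine it as the continuation of $v$ to the contour. It then decays rapidly at both ends, and \eqref{shifted} gives
\[
Q:=\int_\R\bigl(\dot z^{-1}|w'|^2+\dot zV|w|^2\bigr)dx=\int_I\bigl(\ell^{-1}f_1\bar w'-f_2\bar w\bigr)dx .
\]
Put
\[
N^2=\int_I\bigl(|w|^2+\ell^{-2}|w'|^2\bigr)dx,\qquad J=\int_{-\infty}^{x_0+1}e^{-2x}|w|^2dx .
\]
Then $|Q|\le C\|f\|N$. By Lemma \ref{cacc}, the region $x\ge x_0+1$ contributes at most $CJ$ to $Q$ in modulus. Taking imaginary parts and using \eqref{sign}, we find $\ell J\le|Q|+CJ$. So $\ell J\le2|Q|$ for large $\ell$. Taking real parts, we find
\[
\int_I|w'|^2dx\le|Q|+C\ell^2J\le C\ell|Q| .
\]
Thus $N^2\le C|Q|/\ell$, which gives $N\le C\|f\|/\ell$. By \eqref{shifted}, $\|w_1\|_{L^2(I)}$ obeys the same bound. Applying $\Psi^{-1}$ finishes the proof.
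\end{proof}

\subsection{Summation over the angular modes}

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
Since $P(\sigma)^{-1}=L(\sigma)^{-1}\rk^2$, it suffices to continue $L(\sigma)^{-1}$. The surface $\Lambda$ is an increasing union of connected, relatively compact open sets $\mathcal O$ containing the point $2i$ of the physical half-plane. Fix one of them. Take the blocks of Lemma \ref{angular} on a disc containing its projection, with $\ell_0$ so large that Proposition \ref{key} applies to $\sigma\in\bar{\mathcal O}$ and $\lambda=\lambda_{k\ell}(\sigma)$ for all $\ell\ge\ell_0$. Define
\begin{equation}\label{sum}
R(\sigma)=\sum_{|k|<\ell_0}G_k(\sigma,A(\sigma))\Pi_k(\sigma)+\sum_{\ell\ge\ell_0}\sum_{|k|\le\ell}G_k(\sigma,\lambda_{k\ell}(\sigma))\Pi_{k\ell}(\sigma).
\end{equation}

Let $\chi_1\in C_c^\infty((1,\infty))$. By Proposition \ref{key}, the terms of the second sum are holomorphic on $\mathcal O$, and
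\[
\|\chi_1G_k\chi_1\|_{L^2\to H^1}+\ell\,\|\chi_1G_k\chi_1\|_{L^2\to L^2}\le C .
\]
By \eqref{riesz}, the cutoff partial sums are uniformly bounded from $L^2$ to $H^1$ and converge strongly. Their limit is therefore holomorphic.

The first sum is finite. The determinant of $\W_k(\sigma,A(\sigma))$ on $\ran\Pi_k(\sigma)$ is holomorphic and vanishes only at quasinormal modes. It is nonzero at $2i$ by Lemma \ref{physical}, so each term is meromorphic. The kernel of $G_k$ differs from $\W_k^{-1}u_\hor(r)u_\infty(r')$ by the kernel that solves the initial value problem, which is entire in $(\sigma,\lambda)$. The polar part is thus that of a family which factors holomorphically through $\ran\Pi_k$, and so it has finite rank. By Lemma \ref{physical}, $R(\sigma)=L(\sigma)^{-1}$ near $2i$. This proves the continuation for $s=1$.

For other $s$, we work near a point $\sigma_0$ and multiply by a power of $\sigma-\sigma_0$ to remove the pole. The operator $R(\sigma)$ commutes with $A(\sigma)$, which is elliptic on $\Sph^2$. So if $f\in H^{2j}$ has compact support, the angular derivatives of $u=R(\sigma)f$ of order at most $2j$ lie in $H^1_{\mathrm{loc}}$. The equation $L(\sigma)u=f$ expresses $\partial_r^2u$ through $f$, $\partial_ru$ and angular derivatives of $u$ of order at most two. Induction on the number of radial derivatives gives $u\in H^{2j+1}_{\mathrm{loc}}$, with uniform bounds. By \eqref{sum}, the transpose of $R(\sigma)$ with respect to $dr\,d\omega$ is its conjugate by $\varphi\mapsto-\varphi$. Duality and interpolation now give uniform bounds from $H^{s-1}$ to $H^s$ for every $s$, after cutting off. Holomorphy in these norms follows by pairing with test functions.

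Finally, let $\chi$ be admissible and let $\sigma_0$ be a quasinormal mode. Thus $u_\infty=c\,u_\hor$ at $\sigma_0$, for the eigenvalue of some eigenfunction $S$ in the range of a block $\Pi$. Let $\zeta(r)$ pass from $1$ to $0$ inside the shell on which $\chi=1$, and set
\[
u(\sigma)=\bigl(c\,\zeta\,u_\hor(r;\sigma,A(\sigma))+(1-\zeta)\,u_\infty(r;\sigma,A(\sigma))\bigr)\Pi(\sigma)S .
\]
Then $f(\sigma)=P(\sigma)u(\sigma)$ is holomorphic, is supported in the shell, and vanishes at $\sigma_0$. But $R_\chi(\sigma)f(\sigma)=\chi u(\sigma)$ has a nonzero limit. So $\sigma_0$ is a pole.
\end{proof}

\section{Monodromy of the radial equation}\label{s:mon}

Let $|a|\le m$. In this section $\sigma$ is small and $\lambda=\lambda_{k\ell}(\sigma)$. We identify solutions with their Cauchy data at a fixed large radius. Then $\M=\M_{k\ell}(\sigma)$ is a matrix, holomorphic near $\sigma=0$. By \eqref{eig}, the radial equation reads
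\begin{equation}\label{pert}
(\mu u')'+\Bigl(\frac{a^2k^2-4mak\sigma r}\mu-\ell(\ell+1)+\sigma^2q\Bigr)u=0,\qquad q=\frac{(r^2+a^2)^2}\mu+c_{k\ell}(\sigma),
\end{equation}
with $c_{k\ell}$ holomorphic. If we drop the term $\sigma^2q$, then $r=\infty$ becomes a regular singular point with leading powers $r^\ell$ and $r^{-\ell-1}$. This reduced equation has a single-valued solution $u_-=r^{-\ell-1}(1+O(1/r))$, holomorphic in $\sigma$. Let $e_-$ span the line of Cauchy data of $u_-$ at $\sigma=0$, and complete it to a basis $(e_+,e_-)$. In this basis put
\[
Z=\operatorname{diag}(\sigma,1)\quad\text{if }\ell\ge1,\qquad Z=1\quad\text{if }\ell=0 .
\]

\begin{lemma}\label{mono}
For fixed $k$ and $\ell$, we have $Z^{-1}\M Z=1+O(\sigma^2)$. In particular, $\M(0)=1$ and $\tr\M=2+O(\sigma^4)$.
\end{lemma}

\begin{proof}
At $\sigma=0$, the operator in \eqref{ing} is triangular on polynomials, with diagonal entries $j(j+1)-\ell(\ell+1)$. So \eqref{ing} has a polynomial solution of degree $\ell$. The factor $\exp(iak\int\mu^{-1}dr)$ is single-valued near infinity. Together with $u_-$, we have two independent single-valued solutions, and $\M(0)=1$.

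Use first the basis formed by $e_+$ and the data of $u_-$ at $\sigma$. In it, the reduced equation has monodromy $\bigl(\begin{smallmatrix}1&0\\O(\sigma)&1\end{smallmatrix}\bigr)$. If $\ell=0$, then $k=0$ and this matrix is the identity. Restoring $\sigma^2q$ changes the monodromy by $O(\sigma^2)$, which settles the case $\ell=0$.

Let $u_0$ be any single-valued solution of the reduced equation, and let $u$ solve \eqref{pert} with the same data. Then $(\mu(u'u_0-uu_0'))'=-\sigma^2quu_0$. Integrating around the circle, we find that the Wronskian of $\M u$ and $u$ is
\begin{equation}\label{residue}
\mu\bigl((\M u)'u-(\M u)u'\bigr)=-\sigma^2\oint q\,u_0^2\,dr+O(\sigma^4).
\end{equation}
If $\ell\ge1$, then $qu_-^2=O(r^{-2})$ has no residue at infinity. So the upper right entry of $\M$ is $O(\sigma^4)$, and the claim holds in this basis. The change to the basis $(e_+,e_-)$ is an invertible upper triangular matrix with upper right entry $O(\sigma)$. Its conjugate by $Z$ is bounded, with bounded inverse, so the claim persists. Finally, $\tr\M-2=-\det(\M-1)$.
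\end{proof}

\begin{lemma}\label{noteig}
Fix $k$, $\ell$ and $n\ne0$. For small $\sigma\ne0$, the solution $u_\infty$ is not an eigenvector of $\M^n$. If $|a|=m$, neither is $u_\hor$.
\end{lemma}

\begin{proof}
For small $\sigma$ we have $\M=\exp(n^{-1}\log\M^n)$, so an eigenvector of $\M^n$ is an eigenvector of $\M$. The asymptotic formula in Lemma \ref{ode} holds in a sector of opening $3\pi$. Comparing it at $y$ and $e^{2\pi i}y$ shows that the eigenvalue would be $e^{\mp2\pi\eta}=e^{\mp4\pi m\sigma}$. Then $\tr\M=2\cosh(4\pi m\sigma)=2+16\pi^2m^2\sigma^2+O(\sigma^4)$, which contradicts Lemma \ref{mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Take a small $\sigma$ in the physical half-plane such that neither $\sigma$ nor $\gamma\sigma$ is a quasinormal mode. Let $\zeta(r)$ pass from $1$ to $0$ inside an open shell on which $\chi=1$. If $|a|<m$, take the shell in $r>R_0$.

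Suppose $\gamma$ adds $2\pi n\ne0$ to $\arg\sigma$. Let $S$ span $\ran\Pi_{00}(\sigma)$, and put $u=(1-\zeta)u_\infty(\sigma)S$ and $f=P(\sigma)u$. Then $R_\chi(\sigma)f=\chi u$. In the part of the shell beyond $\supp f$, the function $\Pi_{00}R_\chi(\gamma\sigma)f$ is a multiple of $u_\infty(\gamma\sigma)S$, by \eqref{tail} or \eqref{sum}. So $u_\infty(\gamma\sigma)$ and $u_\infty(\sigma)$ are proportional. By \eqref{deck}, this contradicts Lemma \ref{noteig}.

Suppose $|a|=m$ and $\gamma$ changes $\arg(\sigma-ak/2m^2)$ for some $k\ne0$. The same argument applies with $u=\zeta u_\hor(\sigma)S$, where $S$ spans $\ran\Pi_{k|k|}(\sigma)$.
\end{proof}

\begin{rmk}\label{nohorizon}
In the last situation $\Im\kappa>0$, so $u_\hor(\gamma\sigma)$ grows exponentially in $1/(r-m)$ as $r\searrow m$, by Lemmas \ref{ode} and \ref{noteig}. The factor $\exp(i\int K\mu^{-1}dr)$, which passes to coordinates regular at the horizon, grows as well. Now $\zeta u_\hor(\gamma\sigma)S$ is the image under $R(\gamma\sigma)$ of a test function on $X_+$, and it does not extend across the horizon as a distribution. So the cutoff at the horizon in Theorem \ref{main}(ii) cannot be removed.
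\end{rmk}

\section{Estimates near the thresholds}\label{s:thr}

\subsection{Zero energy}

Let $|a|<m$, $\lambda=\lambda_{k\ell}(\sigma)$ and $\nu=\ell+\frac12$. For large $x=\Re z$ we have $K\mu^{-1/2}=\sigma e^z+O(|\sigma|+\nu e^{-x})$. So for small $\sigma$,
\begin{equation}\label{Vlow}
V=\nu^2-\sigma^2e^{2z}+O\bigl((|\sigma|+e^{-x})(\nu^2+|\sigma|^2e^{2x})\bigr),
\end{equation}
uniformly in $k,\ell$. Fix a large $T$, and use the Cauchy data $(v,v'/\nu)$ at $z=T$. At $\sigma=0$ the potential is real, with $|V-\nu^2|\le\nu^2/4$ on $[T,\infty)$. By Sturm comparison, the decaying solution has data proportional to $e_-=(1,-\rho)$, with $\frac12\le\rho\le2$. Put $e_+=(1,\rho)$. Then
\begin{equation}\label{disc}
\text{data } c_+e_++c_-e_-\ \text{ give }\ \Re(v'\bar v)(T)=\nu\rho\,(|c_+|^2-|c_-|^2).
\end{equation}

\begin{prop}\label{outgoing}
There are matrices $E_{k\ell}(\sigma)$ of trace zero and functions $y_{k\ell}(\sigma)$, holomorphic on a fixed disc around $0$, with $E_{k\ell}=O(1)$ and $y_{k\ell}=O(\sigma)$ uniformly in $k,\ell$, such that the following holds. For all $\sigma\in\Lambda$ over this disc, the data of $v_\infty$ in the basis $(e_+,e_-)$ are proportional to
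\begin{equation}\label{formula}
Z\exp\bigl(\sigma^2\log\sigma\;E_{k\ell}(\sigma)\bigr)Z^{-1}\begin{pmatrix}y_{k\ell}(\sigma)\\1\end{pmatrix}.
\end{equation}
\end{prop}

\begin{proof}
We first show that $\M_{k\ell}(\sigma)$ is uniformly bounded. On bounded subsets of $\Re z\ge T-2$ we have $V=\nu^2(1-a_1^2/\mu)+O(\nu)$, where $a_1=ak/\nu$ and $|a_1|\le m$. The function
\[
\xi(z)=T+\int_T^z(1-a_1^2/\mu)^{1/2}dz
\]
differs from $z$ by a $2\pi i$-periodic holomorphic function of size $O(e^{-2T})$. So $\xi=T+it$, $0\le t\le2\pi$, describes a path from $z=T$ to $z=T+2\pi i$. Along it, $\partial_t^2v=-\nu^2v+O(\nu|v|+|\partial_tv|)$. Hence $\nu^2|v|^2+|\partial_tv|^2$ changes by a bounded factor, which proves the bound.

By the Schwarz lemma applied to each entry of $\M-1$, the estimate in Lemma \ref{mono} is now uniform in $k,\ell$. On a fixed disc we can therefore write
\[
N:=(2\pi i)^{-1}\log\M=\sigma^2ZE_{k\ell}Z^{-1},
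\]
with $E_{k\ell}$ as claimed. In particular, $N=O(\sigma)$ uniformly.

Next let $|\arg\sigma|\le\pi$ and $T'\ge T$. Take a contour with $b=0$ for $x\le T'$ and $b=\frac\pi2-\arg\sigma$ for $x\ge T'+5$. By \eqref{Vlow}, it is elliptic on $[T,\infty)$ once $|\sigma|$ is small in terms of $T'$ alone. Here $p=\nu^2$ for $x<T'+5$, and $p=\nu^2+|\sigma|^2e^{2x}$ beyond. Lemma \ref{cacc} gives $\Re(v_\infty'\bar v_\infty)<0$ on $[T,T']$. By \eqref{disc}, the data of $v_\infty$ are proportional to $(y,1)$ with $|y|<1$, for $|\sigma|$ small independently of $k,\ell$. Since $T'$ is arbitrary, any limit of these data as $\sigma\to0$ belongs to a zero energy solution with $|v|$ nonincreasing on $[T,\infty)$. Thus $y\to0$ for fixed $k,\ell$.

Apply $\exp(-N\log\sigma)$ to the line spanned by the data of $v_\infty(\sigma)$. By \eqref{deck}, the resulting line is a single-valued holomorphic function of $\sigma$ on a punctured disc. Evaluating it for $|\arg\sigma|\le\pi$, and shrinking the disc independently of $k,\ell$, we see that it is spanned by $(y_{k\ell},1)$, where $|y_{k\ell}|\le2$ and $y_{k\ell}\to0$ as $\sigma\to0$. The singularity is removable, and the Schwarz lemma gives $y_{k\ell}=O(\sigma)$ uniformly.
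\end{proof}

\begin{proof}[Proof of Theorem \ref{low}]
Suppose $|\sigma|^2(1+|\arg\sigma|)\le c$ with $c$ small. Then $\sigma$ and $\sigma^2\log\sigma$ are small. By \eqref{formula}, the data of $v_\infty$ are proportional to $(y,1)$ with
\begin{equation}\label{ysmall}
y=O(|\sigma|+|\sigma^2\log\sigma|),
\end{equation}
uniformly in $k,\ell$.

Suppose $\sigma$ is a quasinormal mode, and let $u$ be the corresponding smooth separated solution of $P(\sigma)u=0$ on $X$, with indices $k,\ell$. By \eqref{Vlow} and \eqref{disc}, Lemma \ref{cacc} applies on the real interval $[T-2,T)$ with $p=\nu^2$. Let $\zeta(r)$ equal $1$ for $r\le r(T-1)$ and $0$ for $r\ge r(T)$. The lemma bounds the $H^1$ norm of $u$ on $\{r(T-1)<r<r(T)\}$ by $C\|\zeta u\|_{L^2}$. By (S3),
\[
\ell\,\|\zeta u\|_{L^2}\le C\|\zeta u\|_{\bar H^1}\le C\bigl(\|[P(\sigma),\zeta]u\|_{L^2}+\|\zeta u\|_{L^2}\bigr)\le C\|\zeta u\|_{L^2}.
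\]
So $(k,\ell)$ lies in a fixed finite set. For each pair in this set and for small $\sigma$, the second exponent of \eqref{ing} at $r_+$ is not a positive integer. The ingoing solutions therefore form a line that is holomorphic near $\sigma=0$. At $\sigma=0$ it comes from the polynomial solution of \eqref{ing}, so it differs from $\C e_-$. For $c$ small this contradicts \eqref{ysmall}.

For sharpness, take $k=\ell=0$, so that $Z=1$. Let $e(\sigma)$ be holomorphic data of the ingoing solution, with $e(0)$ the data of $u=1$. By \eqref{formula}, $\sigma$ is a quasinormal mode whenever $F(\sigma,\sigma^2\log\sigma)=0$, where
\[
F(\sigma,t)=\det\Bigl(e(\sigma),\ e^{tE_{00}(\sigma)}\begin{pmatrix}y_{00}(\sigma)\\1\end{pmatrix}\Bigr)
\]
is holomorphic for small $\sigma$ and all $t\in\C$. We have $F(0,0)\ne0$.

Here $u_-=\int_r^\infty\mu^{-1}dr=r^{-1}+mr^{-2}+\cdots$ and $q=\mu+4mr+4m^2r^2/\mu+c_{00}$. The coefficient of $1/r$ at infinity is $8m^3$ in $q$, and $4m$ in $qu_-^2$. By \eqref{residue}, neither $e(0)$ nor $e_-$ is an eigenvector of $E_{00}(0)$. If this matrix has eigenvalues $\pm\delta\ne0$, it follows that $F(0,t)=c_1e^{\delta t}+c_2e^{-\delta t}$ with $c_1c_2\ne0$. If it is nilpotent, $F(0,t)$ is affine and not constant. In either case $F(0,t_0)=0$ for some $t_0\ne0$.

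Let $n\to\pm\infty$, and choose $\sigma_*$ with $\pm2\pi i\sigma_*^2=t_0$ and $\arg\sigma_*\in[0,\pi)$. For $\sigma'$ near $\sigma_*$, put $\log\sigma=\log\sigma'-\frac12\log|n|+2\pi in$. Then $F(\sigma,\sigma^2\log\sigma)\to F(0,\pm2\pi i\sigma'^2)$ uniformly in $\sigma'$. Hurwitz's theorem gives zeros $\sigma'_n\to\sigma_*$, and hence the required quasinormal modes.
\end{proof}

\subsection{The superradiant thresholds}

\begin{proof}[Proof of Theorem \ref{super}]
Let $a=m=1$. On $H_k$ we have $A(\frac k2)=\Delta_{\Sph^2}+\frac14k^2\sin^2\theta-k^2$, so $k\le\lambda\le k+\frac14k^2$. For $k\ge2$ this gives $0<\delta<k-\frac12$. The eigenvalue is simple, and extends to a holomorphic function $\lambda(\sigma)$ near $\frac k2$. We take $\arg\sigma$ close to $0$, and use $\epsilon=\sigma\kappa$ as a local coordinate, with $\log\epsilon=\log\sigma+\log\kappa$. In the variable $\xi=z+\log\sigma$, the potential \eqref{Vext} is
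\[
V_\epsilon=\lambda(\sigma)+\tfrac14-(e^\xi+2\sigma+\epsilon e^{-\xi})^2 .
\]
It is even about $\xi_*=\frac12\log\epsilon$; this is the inversion symmetry of Couch and Torrence \cite{CT}. By Lemma \ref{ode} with $y=e^\xi$, there is a solution $F_\epsilon(\xi)$ that decays along $\Im\xi=\frac\pi2$ as $\Re\xi\to+\infty$, and is holomorphic in $\epsilon$ near $0$. Up to nonzero factors, $v_\infty=F_\epsilon(\xi)$ and $v_\hor=F_\epsilon(2\xi_*-\xi)$. These are proportional exactly when $F_\epsilon(\xi_*)F_\epsilon'(\xi_*)=0$.

We have $V_0=-\delta^2-2ke^\xi-e^{2\xi}$, so $F_0$ is a multiple of $e^{-\xi/2}W_{ik,i\delta}(2e^{\xi-i\pi/2})$, where $W$ now denotes Whittaker's function. Its connection formula \cite[Chapter 7, \S11]{Olv} is
\[
W_{ik,i\delta}(t)=\sum_\pm\frac{\Gamma(\mp2i\delta)}{\Gamma(\frac12\mp i\delta-ik)}\,t^{\frac12\pm i\delta}(1+O(t)),\qquad t\to0 .
\]
Since $|\Gamma(\frac12+ix)|^2=\pi/\cosh\pi x$, we obtain, as $\Re\xi\to-\infty$ in a horizontal strip,
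\[
F_0=c_+e^{i\delta\xi}+c_-e^{-i\delta\xi}+O(e^{\Re\xi}),\qquad\Bigl|\frac{c_+}{c_-}\Bigr|^2=e^{2\pi\delta}\,\frac{\cosh\pi(k+\delta)}{\cosh\pi(k-\delta)}=e^{2\delta\vartheta}.
\]

Let $\epsilon\to0$ with bounded argument, and consider the horizontal segment from $i\Im\xi_*$ to $\xi_*$. On it, $|V_\epsilon-V_0|\le C|\epsilon|e^{-\Re\xi}$, so $V_\epsilon-V_0$ has $L^1$ norm $O(|\epsilon|^{1/2})$. The function $V_0+\delta^2$ has bounded $L^1$ norm, so the transfer matrices for $V_0$ are uniformly bounded. By Gr\"onwall's inequality, the Cauchy data of $F_\epsilon$ and $F_0$ at $\xi_*$ differ by $O(|\epsilon|^{1/2})$. Therefore
\[
F_\epsilon(\xi_*)F'_\epsilon(\xi_*)=i\delta\bigl(c_+^2\epsilon^{i\delta}-c_-^2\epsilon^{-i\delta}\bigr)+O(|\epsilon|^{1/2}).
\]
As a function of $\log\epsilon$, the main term has simple zeros on the line $\arg\epsilon=\vartheta$, spaced by $\pi/\delta$. Rouch\'e's theorem gives the sequence $\sigma_n$. Finally, $\vartheta-\pi$ is the mean of $\pi\tanh\pi x$ over $[k-\delta,k+\delta]\subset(\frac12,\infty)$, and so lies in $(\frac\pi2,\pi)$.
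\end{proof}

\end{document}
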